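\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\vc}{\operatorname{vc}}
\newcommand{\dpr}{\operatorname{dp}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\DD}{\mathsf D}
\newcommand{\II}{\mathsf I}
\newcommand{\HH}{\mathsf H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\MM}{\mathbb M}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{VC-density equals dp-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a definable set of finite dp-rank $w$ realizes $O(n^{w+\eps})$ $\varphi$-types over $n$ parameters, for every formula $\varphi$ and every $\eps>0$. Hence the VC-density of a definable set equals its dp-rank. It was open whether dp-rank gives any bound on VC-density. It follows that $\vc^T(m)=m\cdot\vc^T(1)$ in every theory, and that $\vc^T(m)=m$ in every dp-minimal theory with infinite models.
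\end{abstract}

\section{Introduction}

Let $\MM$ be a monster model of a complete theory $T$, and let $X$ be a nonempty definable set in the variables $x$. For a formula $\varphi(x;y)$ and a finite set $B$ of $y$-tuples, put
\[
S_\varphi(X,B)=\bigl\{\{b\in B:\ \models\varphi(a;b)\}:a\in X\bigr\}.
\]
The \emph{VC-density} $\vc(X)$ is the supremum, over all $\varphi$, of $\inf\{r:|S_\varphi(X,B)|=O(|B|^r)\}$. Thus $\vc^T(m)=\vc(\MM^m)$ is the VC-density function of \cite{ADHMS1}. The \emph{dp-rank} $\dpr(X)\in\mathbb N\cup\{\infty\}$ is the supremum of the $n$ for which there are $a\in X$, a set $A$, and $n$ sequences mutually indiscernible over $A$, none of them indiscernible over $Aa$.

Dp-rank is the quantitative form of Shelah's strong dependence. Pillay \cite{Pi} showed that strong dependence is finiteness of a weight defined through average measures, and hoped for a tighter account of the relation between dependence, weight and measure. VC-density is the exponent that governs covering numbers of definable families under arbitrary measures. So the main quantitative question in this direction is whether dp-rank controls VC-density. Versions of it were raised in \cite{ADHMS1,KOU,GH}. In May 2026, Chernikov and Jiang \cite{CJ} recorded as a well-known open problem whether $\vc(X)\le f(\dpr(X))$ holds in NIP theories for \emph{any} function $f$.

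\subsection*{Previous results}
The inequality $\dpr(X)\le\vc(X)$ is easy \cite{DGL,KOU}. Equality holds if $B$ is restricted to indiscernible sequences (Guingona and Hill \cite{GH}; see also \cite{KOU}). Dp-rank also bounds fractional Helly numbers \cite{CJ}. For arbitrary $B$, upper bounds were known only in special classes.
\begin{itemize}
\item Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko \cite{ADHMS1} proved $\vc^T(m)=m$ for weakly o-minimal theories, extending results of Karpinski--Macintyre, Wilkie and Johnson--Laskowski. They proved $\vc^T(m)\le 2m-1$ for $\QQ_p$. In \cite{ADHMS2} they treated abelian groups and certain theories of finite U-rank.
\item Guingona \cite{Gu} proved $\vc^T(2)=2$ for VC-minimal theories.
\item Basu and Patel \cite{BP} proved $\vc^T(m)=m$ for algebraically closed valued fields.
\item Dreier, M\"ahlmann, McCarty, Pilipczuk and Toru\'nczyk \cite{DMMPT} proved an almost linear bound for the edge relation in monadically dependent graph classes.
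\end{itemize}

\subsection*{New results}

\begin{theorem}\label{main}
For every nonempty definable set $X$ in every complete theory, $\vc(X)=\dpr(X)$. In particular, if $\dpr(X)=w<\infty$, then for every $\varphi$ and $\eps>0$ there is $C$ such that
\[
|S_\varphi(X,B)|\le C|B|^{w+\eps}\qquad\text{for all finite nonempty }B.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $T$ be a complete one-sorted theory with infinite models. Then $\vc^T(1)$ is an integer or $\infty$, and $\vc^T(m)=m\cdot\vc^T(1)$ for all $m\ge1$. The theory $T$ is dp-minimal if and only if $\vc^T(m)=m$ for all $m$.
\end{corollary}

So $\vc^T(m)=m$ for $\QQ_p$, for all VC-minimal theories and for all monadically NIP theories, since these are dp-minimal \cite{DGL,BL}.

Several of the earlier bounds hold without $\eps$, but in general it cannot be removed. Take the disjoint union, over all $d$, of a finite $d$-regular graph of girth at least $d$, and subdivide each edge once. This graph is superflat, hence monadically stable \cite{AA}, hence dp-minimal \cite{BL}. The $n$ original vertices of the $d$th graph have $dn/2$ types over them.

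\subsection*{Outline}
Suppose there are too many types, and let $k=w+1$. In Section~\ref{sec:types} we obtain a random $k$-tuple of definable sets with a common point, such that each fixed point is unlikely to lie in any of them. Resampling the sets one at a time gives a rapidly mixing random walk. In Section~\ref{sec:proof} we assign a dimension to the intersection of each subfamily. We show that from any nonempty subfamily one can drop a set so that the dimension increases. This gives dp-rank at least $k$.

The increase comes from two opposing facts. If the dimension cannot increase, then along the walk the common point stays dependent on its initial position (Proposition~\ref{rigid}). But after a bounded number of steps the walk avoids every definable relation of small product measure (Proposition~\ref{gap}).

\section{Preliminaries}

We use two results of Kaplan, Onshuus and Usvyatsov \cite{KOU}.
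\begin{itemize}
\item[(K1)] Dp-rank is subadditive: $\dpr(X\times Y)\le\dpr(X)+\dpr(Y)$.
\item[(K2)] $\dpr(X)\ge n$ if and only if there are a formula $\psi(x;y)$ and an infinite indiscernible sequence, each $n$-element subset of which is cut out by some $\psi(a;y)$ with $a\in X$.
\end{itemize}
By (K2), $\dpr(X)\le\vc(X)$. The inequality $\vc^T(m)\ge m\cdot\vc^T(1)$ follows by coding $m$ copies of a formula into one formula. So Corollary~\ref{cor} follows from Theorem~\ref{main} and (K1).

Suppose $\dpr(X)$ is finite, and name the parameters defining $X$. By (K2), $\varphi(x;y)\wedge x\in X$ is NIP. Eshel and Kaplan \cite{EK} proved that NIP formulas have uniform definability of types over finite sets. Thus there is a formula $\psi(x;z)$ such that, for each finite $A\subseteq X$ with $|A|\ge2$ and each $b$, we have $\varphi(A;b)=\psi(A;c)$ for some tuple $c$ from $A$. Taking for $A$ a set of representatives of $S_\varphi(X,B)$, we see that it suffices to count $\psi$-types in the one-sorted structure $(X,\psi)$. By (K2) and Ramsey's theorem, this structure has dp-rank at most $\dpr(X)$. The case of finite $X$ is trivial. We may therefore make the following assumption.

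\medskip\noindent
\emph{From now on $T$ is countable and one-sorted, $\dpr(\MM)=w$ with $1\le w<\infty$, and $k=w+1$. We count types in one variable.}
\medskip

Then $T$ is NIP, and by (K1) every finite tuple has finite dp-rank. Besides the Sauer--Shelah lemma, we use three standard facts.
\begin{itemize}
\item \emph{Alternation.} For each $\psi(x;y)$ there is $K$ such that every $\psi(a;y)$ changes truth value fewer than $K$ times along any indiscernible sequence. By Ramsey's theorem and compactness, every sufficiently long sequence has a subsequence of prescribed length with the same property.
\item \emph{Nets} \cite{Du}. Under any probability measure, a family of VC-dimension at most $d$ contains an $\eps$-net, for the measure of the symmetric difference, of size at most $\eps^{-C(d)}$, for $0<\eps\le1/2$.
\item \emph{Box inequality.} Let $A$ have measure $\alpha$ in a product of $m$ probability spaces. Draw $t$ independent points from each factor. Then all $t^m$ transversals lie in $A$ with probability at least $\alpha^{t^m}$, by $m$ applications of Jensen's inequality. In particular, a subset of $[n]^m$ containing no $t\times\dots\times t$ box has density $o(1)$ as $n\to\infty$.
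\end{itemize}

The next lemma is a finite-rank form of Pillay's theorem; compare \cite{CJ}. The first paragraph of the proof is Matou\v sek's argument \cite{Ma}.

\begin{lemma}\label{helly}
Fix a formula $\psi(u;y)$. Given a finitely supported probability measure $\nu$ on $y$-tuples, call a set $\psi(a;y)$ \emph{$\beta$-light} if its measure is at most $\beta$. Let $p_N(\beta)$ be the supremum over $\nu$ of the probability that $N$ independent samples lie in a common $\beta$-light set. If $N>w|u|$, then $p_N(\beta)\to0$ as $\beta\to0$.
\end{lemma}

\begin{proof}
Choose $N_0\ge2$ such that $\psi$ cuts out $O(m^{N_0-1})$ sets of indices from any sequence of length $m$. Suppose that $N_0$ samples lie in a common light set with probability $p$. Among $m$ samples, each set of $N_0$ indices is then cut out exactly with probability at least $p(1-\beta)^m$. So $p(1-\beta)^m\binom m{N_0}=O(m^{N_0-1})$. Taking $m=\lfloor1/\beta\rfloor$ gives $p_{N_0}(\beta)\to0$.

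Now suppose $p_N(\beta)>\alpha>0$ for all $\beta$. Fix $t$, take $\beta$ small, and sample $N$ rows of length $t$ from a suitable $\nu$. With probability at least $\alpha^{t^N}-(Nt)^{N_0}p_{N_0}(\beta)>0$, each transversal lies in a light set and no light set contains $N_0$ entries. In that case, whenever $N_0$ entries are chosen in each row, some $\psi(a;y)$ contains the first chosen entry of each row and omits a chosen entry of each row. Ramsey's theorem and compactness give $N$ mutually indiscernible rows with this property. This contradicts (K1).
\end{proof}

\section{Weight and domination for indiscernible sequences}

This section imitates the theory of weight and domination in stable theories. Related notions for indiscernible sequences appear in \cite{KOU,Si}.

A \emph{strand} is a sequence $X=(X(t))_{t\in\QQ}$ of finite tuples. A \emph{system} is a set of strands whose sequence of rows is indiscernible, where row $t$ consists of the $t$th terms of all the strands. Finite concatenations $XY$, subtuples and the empty strand count as members of the system. We regard a finite system as a single strand, and we consider systems up to automorphism.

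Strands of a system are \emph{independent} if they are mutually indiscernible. For two strands we write $X\perp Y$. For this it suffices that $X$ be indiscernible over $Y$, since the indices of $X$ can then be moved to the right of those of $Y$. The next two lemmas also hold for sequences of infinite tuples.

\begin{lemma}\label{local}
Let $X,Y$ belong to a system, and let $J$ be an open interval.
\begin{itemize}
\item[(a)] Suppose $X\not\perp Y$ and $J$ is bounded. Then there is a formula $\theta$, with parameters from the rows of $XY$ outside $J$, such that $\theta(X(t),Y(t))$ and $\theta(X(t),Y(u))$ have different truth values, either for all $t<u$ in $J$ or for all $t>u$ in $J$.
\item[(b)] If $X\perp Y$ and $XY|_J$ is indiscernible over $A$, then $X|_J$ and $Y|_J$ are mutually indiscernible over $A$.
\end{itemize}
\end{lemma}

\begin{proof}
The truth value of a formula in $X(t_1),\dots,X(t_m),Y(u_1),\dots,Y(u_n)$, with $\bar t$ and $\bar u$ increasing, depends only on how $\bar t$ and $\bar u$ interleave. Any two interleavings are connected by moves that shift one $u_j$ onto or off an adjacent $t_i$. If the truth value is not constant, some such move changes it. Treat the other terms as parameters. This gives $\theta$ as in (a) on some interval $J'$, and by indiscernibility on any bounded interval.

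If (b) fails, the same argument over $A$ gives $\theta$ and $J'\subseteq J$. Choose $t_1,u_1<t_2,u_2<\cdots$ in $J'$, with $u_i=t_i$ for even $i$, and with $u_i$ on the side of $t_i$ that changes $\theta$ for odd $i$. The sequence $(X(t_i),Y(u_i))_i$ is indiscernible because $X\perp Y$, and $\theta$ alternates on it. This contradicts NIP.
\end{proof}

By (b) with $J=\QQ$, if $X\perp Y$ and $XY\perp Z$, then $X,Y,Z$ are independent. We use this constantly to regroup independent families.

\begin{lemma}\label{amalg}
Let systems $S$ and $W$ share a strand $Y$, and let $B\perp Y$ be in $S$. Then $S$ and $W$ can be amalgamated over $Y$ into a system in which $B\perp W$.
\end{lemma}

\begin{proof}
Extract from $W$ a sequence $W'$ indiscernible over $B$. Its copy of $Y$ has the same type over $B$ as $Y$, so we may assume it is $Y$. Now extract an indiscernible sequence from the joint rows of $S$ and $W'$. This preserves the types of $S$ and $W'$, and the indiscernibility of $W'$ over $B$.
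\end{proof}

Say that $E$ \emph{dominates} $X$, written $E\rhd X$, if in every system extending $(E,X)$, each strand independent of $E$ is independent of $X$. By amalgamation, $\rhd$ is transitive. In an independent family, any member can be replaced by a strand that it dominates. Moreover,
\begin{equation}\label{prod}
E_1,\dots,E_n\text{ independent and }E_i\rhd X_i\text{ for all }i\quad\Longrightarrow\quad E_1\cdots E_n\rhd X_1\cdots X_n.
\end{equation}
Indeed, suppose $E\rhd X$, $E\perp F$ and $c\perp EF$. Then $cF\perp E$, so $cF\perp X$, so $c\perp XF$. Thus $EF\rhd XF$, and we can replace one factor at a time.

A \emph{pattern of size $n$ on $X$} is an independent family $(H;c_1,\dots,c_n)$, in a system containing $X$, such that $H\perp X$ and $Hc_p\not\perp X$ for each $p$. The \emph{weight} $\wt(X)$ is the largest size of a pattern on $X$. A pattern of that size is \emph{maximal}. We write $c_U$ for $(c_p)_{p\in U}$.

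\begin{lemma}
Every strand has finite weight.
\end{lemma}

\begin{proof}
Take a pattern $(H;\bar c)$ on $X$. Let $J=(-1,1)$ and let $A$ consist of the rows outside $J$. By Lemma~\ref{local}(b), the $c_p|_J$ are mutually indiscernible over $AH$. It suffices to show that none is indiscernible over $AHX(0)$, since $X(0)$ has finite dp-rank. Suppose that $c_p|_J$ is. For $u\in J$ and $\max(0,u)<v<1$, the pairs
\[
(H(0),c_p(0)),\quad(H(0),c_p(v)),\quad(H(u),c_p(v)),\quad(H(u),c_p(u))
\]
all have the same type over $AX(0)$. For the middle step apply Lemma~\ref{local}(b) to $H\perp X$ on $(-1,v)$. Lemma~\ref{local}(a) now gives $Hc_p\perp X$, a contradiction.
\end{proof}

\begin{lemma}\label{free}
\begin{itemize}
\item[(a)] Given $E,X$ in a system, we can add a strand $C\perp E$ with $EC\rhd X$.
\item[(b)] Finite systems $S,W$ sharing a strand $Y$ have a \emph{free amalgam} over $Y$. This means that each strand of $S$ independent of $Y$ is independent of $W$, and each strand of $W$ independent of $Y$ is independent of $S$.
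\end{itemize}
\end{lemma}

\begin{proof}
(a) Among patterns $(H;\bar c)$ on $X$ with $H\bar c\perp E$, take one of largest size, and put $C=H\bar c$. A strand independent of $EC$ but not of $X$ would enlarge it.

(b) Add $D\perp Y$ to $S$ with $YD\rhd S$, and add $C\perp Y$ to $W$ with $YC\rhd W$. Amalgamate so that $D\perp WC$. Then $C\perp YD$, so $C\perp S$. If $B$ is in $S$ and $B\perp Y$, then $B\perp YC$, so $B\perp W$. If $B$ is in $W$ and $B\perp Y$, then $B\perp YD$, so $B\perp S$.
\end{proof}

To \emph{attach} $W$ over $Y$ means to amalgamate it freely over $Y$ with the whole system built so far.

\begin{lemma}\label{union}
If $X_1,\dots,X_n$ are independent and $E\rhd X_i$ for all $i$, then $E\rhd X_1\cdots X_n$.
\end{lemma}

\begin{proof}
First, $\wt(YY')\le\wt(Y)+\wt(Y')$ when $Y\perp Y'$. Given a pattern $(H;\bar c)$ on $YY'$, take $U$ maximal with $Hc_U\perp Y$. Then $(Hc_U;c_{U^c})$ is a pattern on $Y$, and $(HY;c_U)$ is a pattern on $Y'$.

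Put $X=X_1\cdots X_n$, and suppose $g\perp E$ and $g\not\perp X$. Attach over $E$ a maximal pattern $(H;\bar c)$ on $E$. Then $H\perp X$ and $g\perp H\bar c$. Take $U$ maximal with $Hc_U\perp X$. Then $(Hc_U;g,c_{U^c})$ is a pattern on $X$, so
\[
1+\wt(E)-|U|\le\sum_i\wt(X_i).
\]
Next attach, over each $X_i$ in turn, a maximal pattern $(K_i;\bar e_i)$ on $X_i$. By freeness, $Hc_U,K_1\bar e_1,\dots,K_n\bar e_n$ are independent, and $HK_1\cdots K_n\perp E$. Since $E\rhd X_i$, the family $(HK_1\cdots K_n;c_U,\bar e_1,\dots,\bar e_n)$ is a pattern on $E$. So $|U|+\sum_i\wt(X_i)\le\wt(E)$, a contradiction.
\end{proof}

A \emph{pencil} is a system $(l,(a_j)_{j<\omega})$ in which the sequences $(a_j(t))_{j<\omega}$, for $t\in\QQ$, are mutually indiscernible over the set of all terms of $l$.

\begin{proposition}\label{rigid}
In a pencil, $l\rhd a_0$ implies $a_0\rhd a_1$.
\end{proposition}

For intuition, think of distinct points $a_j$ on a line $l$ in an infinite-dimensional projective space. Choose one point on each of $N$ independent lines. A single generic point of their span determines all $N$ choices, so its dp-rank is at least $N$. We reproduce this construction abstractly.

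\begin{proof}
Suppose $l\rhd a_0$ and $a_0\not\rhd a_1$. All triples $(l,a_j,a_{j'})$ with $j<j'$ have the same type.

\step{Step 1: strands of relative weight one.}
This step is modelled on Hyttinen's construction of types of weight one \cite{Hy}. We build a finite system $W$ containing $a=a_0$. Take a maximal pattern $(H;\bar c)$ on $a$, and add $C\perp a$ with $aC\rhd H\bar c$.

For each index $p$ of $\bar c$, do the following. Take a maximal pattern $(K;\bar e)$ on $c_p$, and $C'\perp c_p$ with $c_pC'\rhd c_pK\bar e$. Attach these over $c_p$. Then each of $K$ and $C'$ is independent of $aH\bar cC$, and $Hc_{\ne p}\perp c_pK\bar eC'$. Take $U$ maximal with $HKe_U\perp a$, and put
\[
Z=Hc_p,\qquad G=HKe_U,\qquad P=ZG.
\]
These strands depend on $p$, as does $C'$. They satisfy:
\begin{itemize}
\item[(P1)] $Z\not\perp a$ and $G\perp a$;
\item[(P2)] $a,C,C'$ are independent, $aC\rhd Z$, and $ZC'\rhd P$;
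\item[(P3)] in any system containing $P$, if $E\perp G$ and $E\not\perp Z$, then $EG\rhd Z$.
\end{itemize}
The first two follow from the construction and \eqref{prod}. For (P3), note that $(G;e_{U^c},c_{\ne p})$ is a pattern on $a$, so $|U^c|\le1$. If $F\perp EG$ and $F\not\perp Z$, then $(HK;e_U,E,F)$ is a pattern on $c_p$ of size greater than $\wt(c_p)$. This is impossible.

\step{Step 2: a circuit.}
Let $n$ be large. Let $S_0$ consist of $l,a_1,\dots,a_n$ and, for each $j<j'$, a strand $g_{jj'}$ with $g_{jj'}\perp a_j$ and $g_{jj'}\not\perp a_{j'}$. Attach a copy $W_j$ of $W$ over $a_j$, for $j=1,\dots,n$ in turn. By freeness:
\begin{itemize}
\item[($*$)] if $B_j$ is in $W_j$ and $B_j\perp a_j$ for each $j$, then $S_0,B_1,\dots,B_n$ are independent.
\end{itemize}
For $j<j'$, some $p$ gives $Z_j\perp a_{j'}$. Otherwise the copy of $(H;\bar c)$ in $W_j$, extended by $g_{jj'}$, would be a pattern on $a_{j'}$ of size $\wt(a)+1$. By Ramsey's theorem, one $p$ works for all pairs from a set $I$ of $\wt(l)+2$ indices. Fix that $p$. By freeness the $Z_j$, $j\in I$, are pairwise independent. They are not independent, because $l\rhd a_j$ gives $Z_j\not\perp l$ for each $j$.

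For $J\subseteq I$ we have two observations.
\begin{itemize}
\item[(1)] If $B$ is in $S_0$ and the family $B,(Z_j)_{j\in J}$ is independent, then so is $B,(P_j)_{j\in J}$.

Indeed, $S_0C_J\rhd BZ_J$ by Lemma~\ref{union}. By ($*$) and (P2), the family $S_0C_J,(C'_j)_{j\in J}$ is independent. So $B,(Z_jC'_j)_{j\in J}$ is independent, and $Z_jC'_j\rhd P_j$.
\item[(2)] If $(P_j)_{j\in J}$ is independent and $s\in I\setminus J$, then $G_s\perp P_J$.

Indeed, $S_0C_JC'_J$ dominates each of these $P_j$, hence $P_J$ by Lemma~\ref{union}. It is independent of $G_s$ by ($*$).
\end{itemize}
Take a minimal dependent subfamily of the $Z_j$ and renumber it as $Z_0,\dots,Z_q$. Then $q\ge2$ and $Z_0\not\perp Z_1\cdots Z_q$. By (1) and (2),
\begin{equation}\label{circuit}
\text{for each }s\le q,\text{ the family }G_s,\ (P_i)_{i\ne s}\text{ is independent.}
\end{equation}

\step{Step 3: iteration.}
For every power $N$ of $q$ we build a finite system consisting of a copy of $P=ZG$, a strand $B$, and copies $L^\nu=(l^\nu,a_0^\nu,a_1^\nu)$ of $(l,a_0,a_1)$ for $1\le\nu\le N$, such that:
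\begin{itemize}
\item[(i)] $G,B,L^1,\dots,L^N$ are independent;
\item[(ii)] $Z\not\perp Ba_0^1\cdots a_0^N$;
\item[(iii)] $P\perp Ba_1^\nu l^{\ne\nu}$ for each $\nu$.
\end{itemize}
For $N=1$, take $j<j'$ in $I$ and use $P_j$ and $(l,a_j,a_{j'})$, with $B$ empty. The three conditions follow from ($*$), (P1) and (1).

To pass from $N$ to $qN$, start with $P_0,\dots,P_q$. For $i=1,\dots,q$ in turn, attach over $P_i$ a copy $V_i$ of the system for $N$. Use $P_0$ as the new $P$, use $(G_iB_i)_{1\le i\le q}$ as the new $B$, and use all $qN$ triples.

For (i), start from \eqref{circuit} with $s=0$. Freeness lets us replace each $P_i$ by $V_i$ in turn.

For (ii), (P3) shows that $G_iB_i$ together with the $a_0^\nu$ of $V_i$ dominates $Z_i$. By \eqref{prod}, the new $B$ together with all the $a_0^\nu$ dominates $Z_1\cdots Z_q$. So it is not independent of $Z_0$.

For (iii), let $L^\nu$ lie in $V_s$. Let $F$ be the strand of $V_s$ that (iii) declares independent of $P_s$. Start from \eqref{circuit} and follow the attachments in order. At stage $i\ne s$ replace $P_i$ by $V_i$, and at stage $s$ add $F$. By freeness the family remains independent. Hence $P_0\perp G_sFV_{\ne s}$, which implies (iii).

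\step{Step 4: contradiction.}
Choose $N$ larger than $w$ times the length of the tuple $Z(0)$. By Lemma~\ref{amalg}, extend each $L^\nu$ to a copy of the whole pencil, keeping $B,L^1,\dots,L^N$ independent. By (ii), (iii) and \eqref{prod},
\[
Z\not\perp Ba_0^\nu l^{\ne\nu},\qquad Z\perp Ba_1^\nu l^{\ne\nu}.
\]
So $a_0^\nu$ and $a_1^\nu$ have different types over $ZBl^{\ne\nu}$. Let $A$ consist of all rows $t\ne0$ of the system, together with $B(0)$ and all $l^\nu(0)$. In a formula separating the two types, change $a_0^\nu$ to $a_1^\nu$ one row at a time. Some change alters the truth value, and by indiscernibility we may assume it is in row $0$. Hence none of the sequences $I^\nu=(a_j^\nu(0))_{j<\omega}$ is indiscernible over $AZ(0)$.

However, the $I^\nu$ are mutually indiscernible over $A$. Otherwise some $I^\nu$ is not indiscernible over $l^\nu(0)r$, for a finite tuple $r$ taken from the rows $t\ne0$, from $B(0)$ and from $L^{\ne\nu}(0)$. By Lemma~\ref{local}(b), $L^\nu$ is indiscernible over $r$ on an interval $J$ around $0$. So for every $t\in J$, the sequence $(a_j^\nu(t))_j$ is not indiscernible over $l^\nu r$. These sequences are mutually indiscernible over $l^\nu$, so this contradicts the finite dp-rank of $r$.

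Thus $Z(0)$ has dp-rank at least $N$, contrary to (K1).
\end{proof}

\section{Entropy and mixing}

Random variables in this section take finitely many values. We write $\HH$ for entropy and $\II$ for mutual information. Given a reference law $\pi$ and a law $\rho\ll\pi$, let $\DD(V)$ be the relative entropy of the law of $V$ under $\rho$ with respect to its law under $\pi$. It does not increase when $V$ is replaced by a function of $V$. We use two more standard facts.
\begin{itemize}
\item[(E1)] Suppose $V$ is a function of $V_1$ and also of $V_2$, and $V_1,V_2$ are conditionally independent given $V$ under $\pi$. Then $\DD(V_1,V_2)\ge\DD(V_1)+\DD(V_2)-\DD(V)$. The difference is $\II_\rho(V_1;V_2\mid V)$.
\item[(E2)] $\EE_\rho\log^+(\rho/\pi)\le\DD(\rho\|\pi)+1$. Hence, if $\DD(\rho\|\pi)$ stays bounded, events of $\pi$-probability $o(1)$ have $\rho$-probability $o(1)$.
\end{itemize}

\subsection{Expanders}

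A \emph{tower} is a finite probability space $(\Omega,\pi)$ of full support, with random variables $F_1,\dots,F_k$ and $R_0,\dots,R_k$. Here $R_0=\omega$ is the identity, $R_k$ is constant, and each $R_j$ with $j\ge1$ is a function of $R_{j-1}$ and also a function of $F_j$. A tower is a \emph{$\lambda$-expander} if, for every law $\rho$ on $\Omega$ and every $1\le j\le k$,
\begin{equation}\label{exp}
2\DD(\omega)-\DD(R_{j-1})-\DD(F_j)\ge\lambda\bigl(\DD(\omega)-\DD(R_j)\bigr).
\end{equation}

\begin{lemma}\label{decomp}
Given a tower and $0<\lambda\le1$, there are random variables $Q_1,\dots,Q_k$, jointly distributed with $\omega$ and each a function of the previous one, such that
\[
\sum_j\II(\omega;Q_j\mid F_j)\le\lambda\sum_j\II(\omega;Q_j\mid R_j),
\]
and such that $\omega'=(\omega,Q_1)$, $F'_j=(F_j,Q_j)$ and $R'_j=(R_j,Q_j)$, conditioned on any value of $Q_k$, form a $(\lambda/k)$-expander.
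\end{lemma}

\begin{proof}
Minimize $\Phi=\sum_j[\II(\omega;Q_j\mid F_j)-\lambda\II(\omega;Q_j\mid R_j)]$. To see that the minimum is attained, view the values of $Q_k,\dots,Q_1$ as the levels of a tree. Up to a constant, $\Phi$ is a sum of expectations of continuous functions of the conditional laws of $\omega$ at the nodes. Working down from the root, Carath\'eodory's theorem lets us reweight the children of each node so that at most $|\Omega|+1$ remain, without changing the law at that node or the contribution of its subtree. Compactness now applies. Constant $Q_j$ give $\Phi=0$, so the minimizer satisfies the displayed inequality.

Fix $j$, and let $U$ be any further random variable. Replacing $Q_i$ by $(Q_i,U)$ for all $i\le j$ cannot decrease $\Phi$. Hence
\[
\sum_{i\le j}\II(\omega;U\mid F'_i)\ge\lambda\II(\omega;U\mid R'_j)\ge\lambda\II(F'_j;U\mid R'_j)
=\lambda\bigl[\II(\omega';U\mid R'_j)-\II(\omega';U\mid F'_j)\bigr].
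\]
For $i<j$, $R'_{j-1}$ is a function of $F'_i$, so the $i$th term on the left is at most $\II(\omega';U\mid R'_{j-1})$. The $j$th term is at most $\II(\omega';U\mid F'_j)$. As $k\ge2$, we obtain, with $R'_0=\omega'$,
\[
\II(\omega';U\mid R'_{j-1})+\II(\omega';U\mid F'_j)\ge(\lambda/k)\,\II(\omega';U\mid R'_j).
\]
Let $\pi'$ be the law of $\omega'$ and let $\rho\ll\pi'$. Take $U\in\{0,1\}$ with $\PP(U=1\mid\omega')=\eps\rho(\omega')/\pi'(\omega')$. For each function $V$ of $\omega'$ we have $\II(V;U)=\eps\DD(V)+O(\eps^2)$. Letting $\eps\to0$ gives \eqref{exp} with $\lambda/k$. If $\rho$ is supported on one value of $Q_k$, conditioning $\pi'$ on that value shifts every $\DD$ in \eqref{exp} by the same constant. So \eqref{exp} is preserved.
\end{proof}

\begin{lemma}\label{restrict}
For each $\lambda>0$ there are $\lambda',C>0$ with the following property. For every $\lambda$-expander $\Omega$ and nonempty $A\subseteq\Omega$, there are a $\lambda'$-expander $(\Omega',\pi')$ and a map $\Omega'\to A$ such that each $F_j$ is a function of $F'_j$, and the image $\rho$ of $\pi'$ satisfies $\DD(\rho\|\pi)\le C\log(1/\pi(A))$.
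\end{lemma}

\begin{proof}
Put $L=\log(1/\pi(A))$. Apply Lemma~\ref{decomp} to $\pi(\cdot\mid A)$, with a parameter $\mu$ chosen below. Put $x_j=\II(\omega;Q_j\mid R_j)$, $y_j=\II(\omega;Q_j\mid F_j)$ and $x_0=0$.

Apply \eqref{exp} for $\pi$ to the conditional laws of $\omega$ given $Q_j$, and average. The average of $\DD(V)$ is $\II(V;Q_j)$ plus a number in $[0,L]$, and this number is $L$ for $V=\omega$. Also $\II(\omega;Q_j\mid R_{j-1})\le x_{j-1}$. Therefore $\lambda x_j\le x_{j-1}+y_j+2L$. So $\sum x_j\le C_1(\sum y_j+L)$ for some $C_1=C_1(\lambda,k)\ge1$.

Take $\mu=1/(2C_1)$. Since $\sum y_j\le\mu\sum x_j$, we get $\II(\omega;Q_k)=x_k\le2C_1L$. Hence some value of $Q_k$ gives a conditional law $\rho$ with $\DD(\rho\|\pi)\le(2C_1+1)L$.
\end{proof}

A word $i_1\dots i_r$ in $[k]$ defines a \emph{walk} $\omega^0,\dots,\omega^r$ on a tower. Draw $\omega^0$ from $\pi$. Then draw $\omega^h$ from $\pi$ conditioned on $F_{i_h}=F_{i_h}(\omega^{h-1})$. Each $\omega^h$ has law $\pi$.

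Call a pair $(X,Y)$ with joint law $P$ \emph{$\delta$-mixing} if
\[
\DD(X)+\DD(Y)\le(1+\delta)\DD(X,Y)\qquad\text{for all }\rho\ll P.
\]
This is the entropy form of hypercontractivity; see \cite{CC}.

\begin{lemma}\label{mix}
For $\lambda,\delta>0$ there is a word whose walk has $\delta$-mixing endpoints on every $\lambda$-expander.
\end{lemma}

\begin{proof}
We show by induction on $j$ that for each $\delta$ there is a word in $[j]$ whose endpoints satisfy
\[
\DD(X)+\DD(Y)-\DD(R_j)\le(1+\delta)\DD(X,Y).
\]
Note that $R_j$ is constant along such a walk. For $j=0$ use the empty word. The case $j=k$ is the lemma.

Let $r\ge4/(\lambda\delta)$, and let $u$ be a word for $j-1$ and $1/r$. Use the word $(uj)^r$. It gives a Markov chain $X_0,Y_0,X_1,\dots,Y_{r-1},X_r$, where $X_t\to Y_t$ follows $u$ and $Y_t\to X_{t+1}$ follows $j$. Extend a law $\rho$ on the endpoints to the chain, using the reference conditional law given the endpoints. The relative entropy of the whole chain is then $D=\DD(X_0,X_r)$.

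Put $b_t=\DD(R_{j-1}(Y_t))$ and $a_t=\DD(F_j(Y_t))$. By induction and (E1),
\[
\DD(X_t,Y_t)\ge\DD(X_t)+\DD(Y_t)-b_t-D/r,\qquad
\DD(Y_t,X_{t+1})\ge\DD(Y_t)+\DD(X_{t+1})-a_t.
\]
Apply (E1) along the chain and substitute these bounds. Then use $\DD(X_t)\ge b_t$, $\DD(X_{t+1})\ge a_t$ and \eqref{exp}. This gives
\begin{align*}
2D&\ge\sum_{t\le r}\DD(X_t)+\sum_{t<r}\bigl(\DD(Y_t)-a_t-b_t\bigr)\\
&\ge\sum_{t<r}\Bigl(\DD(Y_t)-\frac{a_t+b_t}2\Bigr)\ge\frac\lambda2\sum_{t<r}\bigl(\DD(Y_t)-\DD(R_j)\bigr).
\end{align*}
So $\DD(Y_t)\le\DD(R_j)+\delta D$ for some $t$. Finally, (E1) at $Y_t$ gives $\DD(X_0)+\DD(X_r)-\DD(Y_t)\le D$.
\end{proof}

\subsection{Mixing pairs avoid definable null sets}

Fix $\delta=1/(10(2w+1))$. It is essential that $\delta$ does not depend on the formula below.

\begin{proposition}\label{gap}
Fix a formula $\theta(x;y)$ with $|x|=1$. Consider a sequence of $\delta$-mixing pairs $(X,Y)$, together with arbitrary functions $a(X)\in\MM$ and $d(Y)\in\MM^{|y|}$. Suppose that $\theta(a(X);d(Y))$ has probability $o(1)$ when $X$ and $Y$ are drawn independently. Then it has probability $o(1)$ under their joint law $P$.
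\end{proposition}

\begin{proof}
Suppose the joint probability is at least $2\gamma>0$ along a subsequence. Let $\mu$ and $\nu$ be the laws of $X$ and $Y$. Let $V_a$ be the set of values of $Y$ satisfying $\theta(a;d(Y))$.

\step{Choosing a scale.}
There is $\kappa\to0$ such that $\nu(V_{a(X)})\le\kappa$ with probability $1-o(1)$. Let $\mathcal V$ be the family of the $V_a$ of measure at most $\kappa$. Put $\eps_m=\exp(-2^m)$, and choose $m_0\to\infty$ with $2\kappa\le\eps_{m_0}$. For $m\ge m_0$ take an $\eps_m$-net in $\mathcal V$ of size at most $\eps_m^{-C}$. For $m=m_0$ take a single set $V_*$.

Let $V^m(X)$ be a member of the $m$th net nearest to $V_{a(X)}$, or $V_*$ if $V_{a(X)}\notin\mathcal V$. If $V_{a(X)}\in\mathcal V$, then $V^m(X)=V_{a(X)}$ for large $m$. Also $\nu(V_*)\to0$. So eventually
\[
\sum_{m\ge m_0}P\bigl(Y\in V^{m+1}(X)\setminus V^m(X)\bigr)\ge\gamma.
\]
Choose $m\ge m_0$ whose term is at least $\gamma/m^2$. Put $\eps=2\eps_m$ and $\ell=\log(1/\eps)$, so that $\ell\to\infty$.

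Call a set \emph{small} if it has the form $V_a\setminus V_{a'}$ and has $\nu$-measure at most $\eps$. Call a constant $c$ \emph{attainable} if, eventually along our sequence, there are functions $z=z(X)$ with at most $\eps^{-c}$ values, all of them small sets, such that $P(Y\in z(X))=\eps^{o(1)}$. We have just shown that some $c$ is attainable. Every attainable $c$ is at least $1$, because $P(Y\in z(X))\le\eps^{-c}\eps$. We reach a contradiction by showing that if $c$ is attainable, then so is $c/2$.

\step{Halving the exponent.}
Let $p=P(Y\in z(X))$, and let $Q$ be $P$ conditioned on this event. Let $Q_z$ be $Q$ conditioned on a value $z$, and let $U_z$ be the corresponding set of values of $X$. For $\rho=Q_z$ we have
\[
\DD(X,Y)=\log\frac1{pQ(z)},\qquad\DD(X)\ge\log\frac1{\mu(U_z)}.
\]
The $U_z$ are disjoint, so $\sum_zQ(z)\log(1/\mu(U_z))\ge\HH_Q(z)$. The average of $\DD(Y)$ is at least $\II_Q(z;Y)$. Averaging the mixing inequality therefore gives
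\[
\II_Q(z;Y)\le(1+\delta)\bigl(\HH_Q(z)+\log(1/p)\bigr)-\HH_Q(z)\le\delta c\ell+o(\ell).
\]

Put $N=2w+1$. Draw $z$ from $Q$, and then $Y_1,\dots,Y_N$ independently from $Q_z$. Draw a fresh $z'$ from the conditional law of $z$ given $\bar Y$. Then all the $Y_i$ lie in $z'$, and
\[
\II(z;z')\le N\,\II_Q(z;Y)\le c\ell/10+o(\ell).
\]
Apply Lemma~\ref{helly} to $\theta(x;y)\wedge\neg\theta(x';y)$ and the law of $d(Y)$ under $Q_z$. It gives a constant $\beta>0$ such that $Q_z(Y\in z')\ge\beta$ with probability at least $3/4$. Put $K=\exp(4\II(z;z')+4)$. By (E2), with probability at least $3/4$ the density of $(z,z')$ with respect to the product of its marginals is at most $K$.

Call $z'$ \emph{good for $z$} if both conditions hold, and let $h(z)$ be the conditional probability of this given $z$. Then $\EE h\ge1/2$. An independent sample from the law of $z$ is good for $z$ with probability at least $h(z)/K$. So a list of $\lceil K\rceil$ independent samples contains a set good for $z$ with probability at least $1-e^{-h(z)}\ge h(z)/2$.

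Hence some fixed list contains good sets for values $z$ of total $Q$-mass at least $1/4$. Let $z^*(X)$ be a member of this list, chosen good for $z(X)$ when possible. Then $P(Y\in z^*(X))\ge p\beta/4=\eps^{o(1)}$, and eventually $\lceil K\rceil\le\eps^{-c/2}$. So $c/2$ is attainable.
\end{proof}

\section{From many types to expanders}\label{sec:types}

\begin{proposition}\label{config}
Let $0<\eps\le1$, and suppose $|S_\varphi(\MM,B)|>|B|^{w+\eps}$ for arbitrarily large finite $B$. Then there are $\lambda>0$, a formula $\sigma(x;s)$, and a sequence of $\lambda$-expanders $(\Omega_N,\pi_N)$ carrying random tuples $s_1,\dots,s_k$, such that:
\begin{itemize}
\item[(a)] $s_j$ is a function of $F_i$ whenever $i\ne j$;
\item[(b)] the sets $\sigma(\MM;s_j(\omega))$, $j\le k$, have a common point for every $\omega$;
\item[(c)] $\sup_{a\in\MM}\pi_N(\sigma(a;s_j))\to0$ for each $j$.
\end{itemize}
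\end{proposition}

\begin{proof}
We use standard monomials, as in \cite{ARS}. Identify $B$ with $[n]$. For $e\subseteq B$, let $f_e$ be the real-valued indicator function of $\bigwedge_{b\in e}\varphi(x;b)$, and put $\|e\|=\sum_{b\in e}2^b$. Call $e$ \emph{standard} if $f_e$ is not in the span of the $f_{e'}$ with $\|e'\|<\|e\|$.

The standard $f_e$ form a basis of the functions on $S_\varphi(\MM,B)$. So there are more than $n^{w+\eps}$ standard sets. Multiplying a linear relation by $f_b$ shows that subsets of standard sets are standard. Every standard $e$ is shattered, since a missing pattern on $e$ expresses $f_e$ through proper subsets of $e$. So standard sets have size at most a constant $d$. Finally, if $e$ is standard and $b^-<b$ for each $b\in e$, then
\begin{equation}\label{nonzero}
\prod_{b\in e}(f_b-f_{b^-})\ne0,
\end{equation}
because this product is $f_e$ plus lower terms.

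\step{Large codegrees.}
Put $\eta=\eps/(2d)$. Start with the hypergraph of standard $k$-sets. While some $(k-1)$-set lies in at least one but fewer than $n^\eta$ edges, delete all those edges. Suppose that nothing remains. For a standard $e$ with $|e|\ge k$, consider the first deletion of an edge contained in $e$. It is caused by a $(k-1)$-set $g\subseteq e$, and $e\setminus g$ lies among the fewer than $n^\eta$ vertices that complete $g$ at that time. So there are $O(n^{k-1+\eta d})=O(n^{w+\eps/2})$ standard sets, a contradiction for large $n$.

Let $\pi$ be uniform on the ordered tuples $\omega=(e_1,\dots,e_k)$ that enumerate remaining edges. Let $F_j=(e_i)_{i\ne j}$, and let $R_1,\dots,R_k$ be constant. Then $\pi(\omega\mid F_j)\le n^{-\eta}$ everywhere.

\step{An expander.}
Apply Lemma~\ref{decomp} with parameter $\eta/(8k^2)$. As $\HH(\omega)\le k\log n$, we get $\sum_j\II(\omega;Q_k\mid F_j)\le(\eta/8)\log n$. So some value of $Q_k$ gives an expander on which the law $\rho$ of $\omega$ satisfies
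\[
\sum_j\EE_\rho\log\frac{\rho(\omega\mid F_j)}{\pi(\omega\mid F_j)}\le\frac\eta8\log n.
\]
Let $G$ be the event that $\rho(\omega\mid F_j)\le n^{-\eta/2}$ for all $j$. By (E2), applied conditionally, and Markov's inequality, $\rho(G)\ge1/2$ for large $n$. The weights $\mu_j(b)=\rho(G\cap\{e_j=b\})$ are at most $n^{-\eta/2}$.

\step{Thin sets.}
Fix $j$, and sort the $b$ of positive weight into dyadic classes according to $\mu_j(b)$. From each class repeatedly remove increasing sequences of length $L$ along which every $\varphi(a;y)$ alternates fewer than $K$ times. Here $K$ depends only on $\varphi$. We can continue until at most $r(L)$ elements remain in the class, for some function $r$. The leftover weight, summed over all classes, is $O(r(L)n^{-\eta/2})$. Let $L\to\infty$ slowly enough that this is $o(1)$.

The first elements of the sequences have total weight at most $2/L$. For any other element $b$ of a sequence, let $b^-$ be its predecessor. For each $a$, the $b$ with $f_b(a)\ne f_{b^-}(a)$ have total weight at most $2K/L$.

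Let $A$ be the part of $G$ on which $e_j^-$ is defined for every $j$. Its measure is at least $1/3$ for large $n$. On $A$ put $s_j=(e_j,e_j^-)$, and let $\sigma(x;y,y')$ be $\neg(\varphi(x;y)\leftrightarrow\varphi(x;y'))$. Apply Lemma~\ref{restrict} to $A$. Then (a) is clear, (b) follows from \eqref{nonzero}, and (c) follows from the bound $2K/L$ and (E2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Suppose the theorem fails, and take the expanders of Proposition~\ref{config}. Put $s=(s_1,\dots,s_k)$. For $S\subseteq[k]$ put $\sigma_S=\bigcap_{i\in S}\sigma(\MM;s_i)$, a random definable set.

Fix a nonprincipal ultrafilter on the indices $N$. In the following definitions and in Step 1, sets and parameters may depend on $N$, while formulas and grid sizes may not. An event is \emph{null} if the ultralimit of its probabilities is $0$, and \emph{positive} otherwise. If an event is null for every choice of parameters, then the supremum of its probabilities over the parameters has ultralimit $0$.

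An \emph{$m$-shape} consists of formulas $\theta_1(x;y_1),\dots,\theta_m(x;y_m)$ and an integer $K$. A \emph{grid of size $n$} of this shape is an array $(b_{p,u})_{p\le m,u\le n}$ such that each family $(\theta_p(x;b_{p,u}))_{u\le n}$ is $K$-inconsistent. Its \emph{cells} are the sets $\bigcap_p\theta_p(\MM;b_{p,\eta(p)})$, for $\eta\in[n]^m$. A set \emph{crosses} the grid if it meets every cell. A \emph{subgrid} is obtained by keeping equally many parameters for each $p$. When $m=0$, a grid of any size has the single cell $\MM$.

Let $m(S)$ be the largest $m$ for which some $m$-shape has, for every $n$, a grid of size $n$ that $\sigma_S$ crosses on a positive event. By Proposition~\ref{config}(b), $m=0$ qualifies. Also $m(S)\le w$. Indeed, from arbitrarily large grids with nonempty cells, Ramsey's theorem and compactness give $m$ mutually indiscernible sequences, none of them indiscernible over a point of a cell. Clearly $m(S\setminus\{i\})\ge m(S)$. It suffices to prove the following.

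\medskip\noindent
\textbf{Claim.} \emph{If $S\ne\emptyset$, then $m(S\setminus\{i\})>m(S)$ for some $i\in S$.}
\medskip

Starting from $S=[k]$, the Claim gives $m(\emptyset)\ge k>w$, a contradiction. So assume that $S\ne\emptyset$ and
\begin{equation}\label{stuck}
m(S\setminus\{i\})=m(S)=m\qquad\text{for all }i\in[k].
\end{equation}
Fix a shape witnessing $m(S)=m$.

\step{Step 1: settling all formulas.}
A \emph{setup} consists, for each $n$, of a grid $\Gamma_n$ of size $n$ of this shape, a positive event $A_n$, and points $f(\omega,\eta)$ lying in $\sigma_S(\omega)$ and in cell $\eta$ of $\Gamma_n$, for all $\omega\in A_n$ and all $\eta$. A setup exists. A \emph{refinement} is a setup each of whose terms comes from a term of the old setup by passing to a subgrid and a positive subevent.

Fix a formula $\psi(x;y)$ and $i\in[k]$. For a subgrid $\Gamma$ of $\Gamma_n$ and a parameter $d$, let $\operatorname{Sep}(\Gamma,d)$ be the set of $\omega\in A_n$ for which there is $\omega'\in A_n$ with $F_i(\omega')=F_i(\omega)$ and
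\[
\psi(f(\omega,\eta);d)\wedge\neg\psi(f(\omega',\eta);d)\quad\text{for all cells $\eta$ of }\Gamma.
\]
Call $(\psi,i)$ \emph{settled} if there is $n_0$ such that these events are null for all $n$, all $d$ and all $\Gamma$ of size $n_0$. This property passes to refinements.

Every setup has a refinement in which $(\psi,i)$ is settled. Otherwise we can refine $L$ times, for any $L$, each time passing to positive events $\operatorname{Sep}(\Gamma,d)$. Each resulting term comes with parameters $d_1,\dots,d_L$. For each of its $\omega$, each cell and each $u\le L$, the set $\sigma_{S\setminus\{i\}}(\omega)$ contains a point of the cell satisfying
\[
\neg\psi(x;d_u)\wedge\bigwedge_{v<u}\psi(x;d_v).
\]
This point is $f(\omega',\eta)$, for the witness $\omega'$ at stage $u$; we use Proposition~\ref{config}(a). Pass to a long subsequence of the $d_u$ with bounded alternation, and split it into consecutive pairs. With the formula $\psi(x;y)\wedge\neg\psi(x;y')$, these pairs extend the grid to one of a fixed $(m+1)$-shape. So $m(S\setminus\{i\})>m$, contrary to \eqref{stuck}.

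Settle the countably many pairs $(\psi,i)$ in turn, and take the $n$th term of the $n$th setup. In the resulting setup, each $(\psi,i)$ has an $n_0$ that works for all sufficiently large $n$.

\step{Step 2: new expanders.}
Apply Lemma~\ref{restrict} to $A_n$. The resulting expansion constant $\lambda'$ does not depend on $n$ or $N$. For fixed $n$, null events remain null, by (E2). There are only countably many formulas and shapes. So we can choose one index $N=N(n)$ for each $n$, and obtain a sequence of $\lambda'$-expanders with the following properties as $n\to\infty$.
\begin{itemize}
\item[(A)] $\sup_a\PP(\sigma(a;s_i))\to0$ for each $i$.
\item[(B)] For each $i$ and each $(m+1)$-shape there is $n^*$ such that $\PP(\sigma_{S\setminus\{i\}}\text{ crosses }\Gamma)\to0$, uniformly over grids $\Gamma$ of that shape and of size $n^*$.
\item[(C)] For each $(\psi,i)$, the union of the events $\operatorname{Sep}(\Gamma,d)$, over all subgrids $\Gamma$ of $\Gamma_n$ of size $n_0$, has probability $o(1)$, uniformly in $d$.
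\end{itemize}
Property (B) comes from \eqref{stuck}. From now on we use only these expanders. They inherit $s$, $f$ and Proposition~\ref{config}(a). By Lemma~\ref{mix}, fix a word $i_1\dots i_r$ whose walk has $\delta$-mixing endpoints $X=\omega^0$ and $Y=\omega^r$. Let $\eta$ be a uniformly random cell of $\Gamma_n$, and let $X'$ be a copy of $X$, with $\eta$, $X'$ and the walk independent.

\step{Step 3: the end of the walk does not see the starting point.}
We show that for every formula $\theta$,
\begin{equation}\label{blind}
\sup_c\ \PP\bigl[\theta(f(X,\eta);s(Y),c)\not\leftrightarrow\theta(f(X',\eta);s(Y),c)\bigr]\to0.
\end{equation}

Consider one step $(\omega,\omega')$ of the walk and a parameter $d$. By (C), with probability $1-o(1)$ the set of cells where $\theta(f(\omega,\eta);d)\wedge\neg\theta(f(\omega',\eta);d)$ holds contains no subgrid of size $n_0$. By the box inequality, this set then has density $o(1)$. The pair $(\omega,\omega')$ is exchangeable, so the same holds with the roles reversed. Summing over the $r$ steps gives
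\[
\sup_d\ \PP\bigl[\theta(f(X,\eta);d)\not\leftrightarrow\theta(f(Y,\eta);d)\bigr]\to0.
\]

Let $U(\eta,d)$ be the less likely of the event $\{\omega:\theta(f(\omega,\eta);d)\}$ and its complement. For any event $U$ of probability $\alpha\le1/2$, apply the mixing inequality to the law of $(X,Y)$ conditioned on $U\times U$. As $\delta\le1/3$, it gives $\PP(X,Y\in U)\le\alpha^{3/2}\le3\alpha/4$. So $\alpha\le4\PP(X\in U,Y\notin U)$. Hence
\begin{equation}\label{minor}
\sup_d\ \PP\bigl[X\in U(\eta,d)\bigr]\to0.
\end{equation}

By \eqref{minor}, $\PP[X'\in U(\eta,(s(Y),c))]\to0$ uniformly in $c$. The same holds with $X$ in place of $X'$. Otherwise, by Markov's inequality, we could fix $c$ and $\eta$ along a subsequence so that the event $X\in U(\eta,(s(Y),c))$ has joint probability bounded below and product probability $o(1)$. This event has the form $\theta'(f(X,\eta);d(Y))$, where $\theta'(x;y,z,v,v')$ is $\theta(x;y,z)\leftrightarrow v=v'$. That contradicts Proposition~\ref{gap}. The two estimates together prove \eqref{blind}.

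\step{Step 4: a limit system.}
For each $n$, consider the following random array. For each $t\in\QQ$, independently, run a walk $\omega^0(t),\dots,\omega^r(t)$ with extra samples. At step $h$ put $\omega^h_0(t)=\omega^{h-1}(t)$. Draw $\omega^h_j(t)$, for $j\ge1$, independently from the same fibre of $F_{i_h}$, and continue with $\omega^h(t)=\omega^h_1(t)$. Also draw independent uniform indices $u_p(v)\in[n]$, for $p\le m$ and $v\in\QQ$. The entries of the array are
\[
b_p(v)=b_{p,u_p(v)},\qquad s^h(t)=s(\omega^h(t)),\qquad
a^h_j(t,\bar v)=f\bigl(\omega^h_j(t),(u_p(v_p))_{p\le m}\bigr),
\]
where $(b_{p,u})=\Gamma_n$. We claim that $\MM$ contains an array with the same indexing that satisfies the following.
\begin{itemize}
\item[(L1)] Every formula in finitely many entries whose probability tends to $1$ is true.
\item[(L2)] For each $h$, the sequences $\bigl((a^h_j(t,\bar v))_{\bar v}\bigr)_{j<\omega}$, for $t\in\QQ$, are mutually indiscernible over all the $b_p(v)$ and all the $s^h_i(t)$ with $i\ne i_h$.
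\item[(L3)] The type of the array is invariant under order automorphisms of $\QQ$ applied separately to each of the indices $t,v_1,\dots,v_m$.
\end{itemize}
Conditions (L1) and (L2) are preserved under such reindexing. So by compactness and the product Ramsey theorem, it suffices to show that each finite part of (L2) has probability bounded below, independently of $n$.

Suppose this finite part involves $q$ values of $t$ and the columns $j\le L$. Condition on the indices $u_p(v)$. Let $g_h(\bar\omega)$ be the probability that the requirements at step $h$ hold, given that the $q$ walks are at $\bar\omega$ just before that step. We show that for each $\alpha>0$ there is $\beta>0$, independent of $n$ and of the indices, such that $\PP(g_h<\beta)<\alpha$.

By the product Ramsey theorem there is $L'$ such that any $q$ sequences of length $L'$, each lying in a fibre of $F_{i_h}$, have subsequences of length $L+1$ meeting the requirements. Put $\beta=2^{-qL'}\alpha^{(L')^q}$, and suppose $\PP(g_h<\beta)\ge\alpha$. Draw $q$ independent values of $F_{i_h}$, and $L'$ independent points in each of these fibres. By the box inequality and Jensen's inequality, all transversals satisfy $g_h<\beta$ with probability at least $\alpha^{(L')^q}$. There are at most $2^{qL'}$ choices of subsequences, and each has the law of the samples at step $h$. So with probability at least $\beta$, the requirements at step $h$ hold and the starting tuple has $g_h<\beta$. This contradicts the definition of $g_h$.

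Consequently, if the first $h-1$ steps succeed with probability at least $2\alpha$, then the first $h$ steps succeed with probability at least $\alpha\beta$. Induction on $h$ proves the claim.

Fix an array satisfying (L1)--(L3). Lemma~\ref{helly} and (L1) give:
\begin{itemize}
\item[(L4)] Let $y_1,y_2,\dots$ be tuples of entries whose random counterparts are independent and identically distributed. If $\sup_c\PP(\chi(c;y_1))\to0$, then no $c$ satisfies $\chi(c;y_i)$ for all $i$.
\end{itemize}
By (L3), the sequences $b_p$, $s^h$ and $a^h_j=(a^h_j(t,(t,\dots,t)))_t$ form a system, in which $b_1,\dots,b_m,s^h$ are independent for each $h$. Put
\[
l^h=(s^h_i)_{i\in S\setminus\{i_h\}}\,b_1\cdots b_m.
\]
By (L2), $(l^h,(a^h_j)_j)$ is a pencil. By (L1), $a^h_1=a^{h+1}_0$, each family $(\theta_p(x;b_p(v)))_v$ is $K$-inconsistent, and $a^h_j(t)$ lies in $\sigma_{S\setminus\{i_h\}}(s^h(t))$ and satisfies every $\theta_p(x;b_p(t))$.

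\step{Step 5: $l^h\rhd a^h_0$.}
Suppose $E\perp l^h$ and $E\not\perp a^h_0$. Lemma~\ref{local}(a) gives an interval $J$ and a formula $\psi(x;y,c)$, with $c$ from the rows outside $J$, such that $a^h_0(t)$ satisfies
\[
\psi(x;E(t),c)\not\leftrightarrow\psi(x;E(u),c)
\]
for some $t\ne u$ in $J$. By Lemma~\ref{local}(b), the restrictions to $J$ of $E$, $b_1,\dots,b_m$ and $(s^h_i)_{i\in S\setminus\{i_h\}}$ are mutually indiscernible over $c$. So for all $t$, $\bar v$ and $u<u'$ in $J$, the set $\sigma_{S\setminus\{i_h\}}(s^h(t))$ contains a point satisfying
\[
\bigwedge_p\theta_p(x;b_p(v_p))\ \wedge\ \bigl(\psi(x;E(u),c)\not\leftrightarrow\psi(x;E(u'),c)\bigr).
\]
Along pairs $u_1<u'_1<u_2<u'_2<\cdots$, the last conjunct is $K'$-inconsistent for some $K'$, by bounded alternation. Thus there are arbitrarily large grids of one $(m+1)$-shape, each crossed by $\sigma_{S\setminus\{i_h\}}(s^h(t))$ for all $t\in J$. Being a grid of a given shape and size, and crossing it, are first-order conditions. So this contradicts (B) and (L4).

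\step{Step 6: contradiction.}
By Proposition~\ref{rigid}, $a^h_0\rhd a^h_1$ for every $h$. Hence $a^1_0\rhd a^r_1$.

Take $i\in S$. By (L1), $\sigma(a^r_1(0);s^r_i(0))$ holds. If $s^r\perp a^r_1$, then $\sigma(a^r_1(0);s^r_i(t))$ would hold for all $t$, contrary to (A) and (L4). So $s^r\not\perp a^r_1$, and therefore $s^r\not\perp a^1_0$.

Write $\bar t=(t,\dots,t)$. By Lemma~\ref{local}(a), there are a formula $\theta$, an interval $J$ and a parameter $c$ from the rows outside $J$ such that
\[
\theta\bigl(a^1_0(t,\bar t);s^r(t),c\bigr)\not\leftrightarrow\theta\bigl(a^1_0(u,\bar u);s^r(t),c\bigr),
\]
either for all $t<u$ in $J$ or for all $t>u$ in $J$. The entry $s^r(t)$ has no indices $v_p$, and all indices of $c$ lie outside $J$. So by (L3) we may replace $a^1_0(u,\bar u)$ by $a^1_0(u,\bar t)$ on the right.

Take infinitely many disjoint pairs $(t,u)$ of this kind. The random counterparts of the triples
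\[
\bigl(a^1_0(t,\bar t),\ a^1_0(u,\bar t),\ s^r(t)\bigr)
\]
are independent copies of $(f(X,\eta),f(X',\eta),s(Y))$. This contradicts \eqref{blind} and (L4). The Claim, and with it Theorem~\ref{main}, is proved.\qed

\end{document}
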